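\documentclass[11pt]{article}
\usepackage{geometry,amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\He}{\mathrm{He}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Distances to the normal distribution with Esseen's constant}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the best constant in the Berry--Esseen inequality for independent summands which need not be identically distributed. We prove that the Kolmogorov distance to the normal distribution is at most $c_EL-\gamma L^3+O(L^4)$, where $L$ is the Lyapunov ratio, $c_E=0.4097\ldots$ is Esseen's constant and $\gamma=0.0252\ldots$ Both coefficients are optimal. We deduce that the conjectured inequality, with constant $c_E$ and no remainder, holds whenever no summand carries more than a fixed fraction of the variance. For symmetric summands the constant can then be lowered to $1/\sqrt{2\pi}$. We also obtain optimal bounds for prescribed skewness, and a two-term expansion of the best constant for $n$ identically distributed summands. The conjecture remains open for sums with a large summand.
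\end{abstract}

\section{Introduction}

Let $S$ be the sum of independent centred random variables $X_1,\dots,X_n$ with finite third moments. Write $\sigma_j^2=\E X_j^2$, $\beta_j=\E|X_j|^3$ and
\[
B^2=\sum_j\sigma_j^2>0,\qquad \beta=\sum_j\beta_j,\qquad \mu=\sum_j\E X_j^3 .
\]
With $\Phi$ the standard normal cdf, we are concerned with three quantities:
\begin{itemize}
\item Kolmogorov distance: $\Delta=\sup_x|\Prob(S\le x)-\Phi(x/B)|$;
\item Lyapunov ratio: $L=\beta/B^3$;
\item skewness: $M=\mu/B^3$, so that $|M|\le L$.
\end{itemize}
The inequality $\Delta\le C_0L$ is the model for explicit bounds on distances between distributions. It is the first example in the study of such bounds by Ernst and Swan \cite{ES}, where its best constant can only be given as an interval. The following examples summarize what is known about that constant.

\begin{exm}[Berry--Esseen, 1941--42]
The best constant $C_0$ is finite \cite{Berry,Esseen42}. Shevtsova \cite{Shev13} proved that it is at most $0.5583$, and at most $0.4690$ if the summands are identically distributed.
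\end{exm}

\begin{exm}[Esseen, 1956]
For i.i.d.\ summands with a fixed law, $\limsup_n\Delta/L$ is at most
\[
c_E=\frac{\sqrt{10}+3}{6\sqrt{2\pi}}=0.40973\ldots,
\]
with equality for the centred Bernoulli law of parameter $(4-\sqrt{10})/2$, see \cite{Esseen56}. This ruled out the value $1/\sqrt{2\pi}$ suggested by Kolmogorov \cite{Kolm}. The conjecture that $C_0=c_E$ is usually attributed to Zolotarev \cite{Zol}.
\end{exm}

\begin{exm}[Chistyakov, 2001--02]\label{ex:chis}
For arbitrary independent summands, $\Delta\le c_EL+O(L^{40/39}|\log L|^{7/6})$ as $L\to0$, see \cite{Chis}. Smaller remainders, still positive, are due to Shevtsova \cite{Shev12}.
\end{exm}

\begin{exm}[Schulz, 2016; He and Cheng, 2026]\label{ex:hc}
The inequality $\Delta\le c_EL$ holds for all binomial laws \cite{Schulz}. It also holds for i.i.d.\ summands once $n$ exceeds a threshold which does not depend on their law \cite{HC}.
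\end{exm}

Example \ref{ex:chis} allows general summands but has a positive remainder. Example \ref{ex:hc} has no remainder but needs a common law. There is little room between the two. Binomial laws come within $O(L^3)$ of the conjectured bound, whereas third moments only control the Edgeworth expansion up to $O(L)$. Moreover, general summands may live on many scales and lie close to many slightly different lattices.

Our method is Fourier analytic, rather than Steinian as in \cite{ES}. It starts from Prawitz's smoothing inequality \cite{Pra72}, a standard tool for this problem since \cite{Pra75}. As in \cite{Esseen56,Chis,HC}, the guiding principle is that a nearly extremal sum must be nearly lattice. We implement it by placing the cut-off of the smoothing inequality exactly at the first deep critical point of
\[
\psi(t)=\sum_j\big(1-|\E e^{itX_j}|^2\big).
\]
Let $v$ be the value of $\psi$ at that point. Because $\psi'$ vanishes there, Esseen's moment inequality for lattice laws survives with an error linear in $v$. This costs $O(vL^3)$ in the final bound. The smoothing inequality, on the other hand, improves by a multiple of $\min(v,1)L^2$. The gain exceeds the cost, and what remains is a computation for the binomial law.

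Our results are of two kinds.
\begin{itemize}
\item The first is a bound with an optimal second term (Theorem \ref{thm:main} and Corollary \ref{cor:esseen}). For all independent summands,
\[
\Delta\le c_EL-\gamma L^3+CL^4,\qquad \gamma=0.0252\ldots,
\]
with $C$ an absolute constant. Equality holds up to $O(L^4)$ along a sequence of binomial laws. The first two terms are also identified for each value of $|M|/L$ in $[0,1)$.
\item The second concerns the conjecture itself (Corollaries \ref{cor:feller} and \ref{cor:iid}). There is an absolute constant $\eta>0$ such that
\[
\max_j\sigma_j\le\eta B\quad\Longrightarrow\quad \Delta\le c_EL .
\]
If in addition $M=0$, then $\Delta\le L/\sqrt{2\pi}$. For $n$ i.i.d.\ summands the best constant equals $c_E-\gamma'/n+O(n^{-3/2})$, with $\gamma'=0.0273\ldots$
\end{itemize}
We do not prove that $C_0=c_E$. All our constants are effective, but we have not computed $\eta$, and we do not lower the numerical upper bounds on $C_0$.

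The paper is organized as follows. Section \ref{sec:form} sets up the smoothing inequality, Section \ref{sec:mom} gives the moment inequality, and Section \ref{sec:exp} expands the resulting integrals. Section \ref{sec:bounds} contains the bounds on the Kolmogorov distance and some examples. The proofs are in the Appendix.

\section{Resonances, moments and expansions}

\subsection{Formalism}\label{sec:form}

Fix $a_0\in(0,1)$ and a parameter $a\in[-a_0,a_0]$. Positive constants $c,C$, constants implied by $O(\cdot)$, and the threshold in the phrase ``$L$ is small'' depend only on $a_0$.

Let $f_j$ be the characteristic function of $X_j$, let $f=\prod_jf_j$, and let $\tilde X_j$ be the difference of two independent copies of $X_j$. Put
\[
\psi_j(t)=1-|f_j(t)|^2=\E[1-\cos t\tilde X_j],\qquad \psi=\sum_j\psi_j .
\]
Then $|f|\le e^{-\psi/2}$.

\begin{defn}[Resonances]
A \emph{resonance} is a point $t>0$ such that $\psi'(t)=0$ and $\psi(t)\le L^{-1/2}$. Let $T_1$ be the infimum of the resonances, with $T_1=\infty$ if there are none. The \emph{cut-off} is
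\[
T=\min\big(T_1,\,AB^2/\beta\big),\qquad A=4\pi\frac{1+a_0}{1-a_0}.
\]
The sum is \emph{resonant} if $T=T_1$.
\end{defn}

\begin{lem}\label{lem:valley}
Let $L\le1/50$. Then $T\ge B^2/(8\beta)$, and $T_1$ is a resonance if it is finite. Moreover
\[
\psi(t)\ge\min\big\{L^{-1/2},\ \tfrac12B^2t^2,\ \tfrac12B^2(T-t)^2\big\}\qquad(0\le t\le T).
\]
\end{lem}

Multiplying all summands by a positive number divides $T$ by that number and does not change $\Delta$, $L$ or $M$. So the following normalization is harmless.

\medskip
\noindent\textbf{Assumption A.} The ratio $L$ is small and $T=2\pi$.
\medskip

We write $\eps=1/B$ and $v=\psi(2\pi)$. Under Assumption A, Lemma \ref{lem:valley} gives $cB^2\le\beta\le CB^2$, so that $c\eps\le L\le C\eps$. It also gives
\begin{equation}\label{eq:decay}
|f(t)|+|f(2\pi-t)|\le2e^{-B^2t^2/4}+2e^{-c\sqrt B}\qquad(0\le t\le\pi).
\end{equation}
In the resonant case, $\psi'(2\pi)=0$ and $v\le C\sqrt B$.

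\begin{thm}[Prawitz \cite{Pra72}; see also \cite{Vaaler}]
If an integrable random variable $S$ has characteristic function $f$, then for all real $x$
\[
\Prob(S\le x)\le\frac12+\frac1\pi\int_0^{2\pi}\Re\big[\K(t)e^{-itx}f(t)\big]\,dt,
\quad
\K(t)=\frac12\Big(1-\frac t{2\pi}\Big)\Big(1+i\cot\frac t2\Big)+\frac i{2\pi}.
\]
\end{thm}

Introduce the kernels
\[
\K_0(t)=\frac1{1-e^{it}}=\frac12\Big(1+i\cot\frac t2\Big),\qquad
\K_1(t)=\frac t{4\pi}+\frac i{2\pi}\Big(\frac t2\cot\frac t2-1\Big).
\]
Then $\K(t)=\K_0(t)-\K_1(t)$ and $\K(2\pi-t)=\overline{\K_1(t)}$. Folding the integral at $\pi$ yields
\begin{equation}\label{eq:smooth}
\Prob(S\le x)\le I_0(x)+I_1(x),
\end{equation}
where
\begin{align*}
I_0(x)&=\frac12+\frac1\pi\int_0^\pi\Re\big[\K_0(t)e^{-itx}f(t)\big]\,dt,\\
I_1(x)&=\frac1\pi\int_0^\pi\Big(|\K_1(t)|\,|f(2\pi-t)|-\Re\big[\K_1(t)e^{-itx}f(t)\big]\Big)dt .
\end{align*}

\begin{exm}[Lattice laws]\label{ex:lattice}
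For an integer $k$ we have
\[
\Re[\K_0(t)e^{ikt}]=-\frac{\sin((k-\frac12)t)}{2\sin(t/2)},
\]
whose integral over $(0,\pi)$ is $-\frac\pi2\operatorname{sign}(k-\frac12)$. Hence $\Prob(S\le x)=I_0(x)$ whenever $S-x$ is integer valued.
\end{exm}

\subsection{Moments of nearly lattice summands}\label{sec:mom}

Given $R\ge2$, define
\[
\bar\beta_j=\E\big[|X_j|^3\I[|X_j|>R]\big],\qquad \bar\beta=\sum_j\bar\beta_j,\qquad m_{j,r}=\E\big[X_j^r\,\I[|X_j|\le R]\big]\quad(r=3,4,5).
\]
Let $\mathcal J=\{j:\beta_j\le2R^3\}$. Then $\sigma_j\le2R$ for $j\in\mathcal J$, and $\beta_j\le2\bar\beta_j$ for $j\notin\mathcal J$. Our substitutes for the cumulants of $S$ are
\[
\kappa_3=\sum_jm_{j,3},\qquad
\kappa_4=\sum_{j\in\mathcal J}(m_{j,4}-3\sigma_j^4),\qquad
\kappa_5=\sum_{j\in\mathcal J}(m_{j,5}-10\sigma_j^2m_{j,3}).
\]
A Bernoulli variable with parameter $p=1-q$ has $r$th cumulant $pq\,\lambda_r^*(q-p)$, where
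\[
\lambda_3^*(u)=u,\qquad\lambda_4^*(u)=\tfrac12(3u^2-1),\qquad\lambda_5^*(u)=3u^3-2u .
\]

\begin{prop}\label{prop:mom}
One can choose $R=R(a_0)\ge2$ so that the following holds. For all $X_1,\dots,X_n$ and $|a|\le a_0$, there is a number $D\ge\sum_j\E[|X_j|^3\I[|X_j|>2]]$ such that
\begin{equation}\label{eq:G}
G:=\frac{2(\beta-a\mu)}{1-a^2}-B^2-\bar\beta\ \ge\ \frac{\psi'(2\pi)}{4\pi}+cD-Cv
\end{equation}
and
\begin{equation}\label{eq:cum}
|\kappa_r-\lambda_r^*(a)B^2|\le C\big(B\sqrt{D+v}+D+v\big)\qquad(r=3,4,5).
\end{equation}
\end{prop}

From now on $R$ has this value. Note that $\bar\beta\le D$.

\begin{rmk}
If each summand lives on a translate of $\mathbb Z$, then $v=\psi'(2\pi)=0$. For $a=\sqrt{10}-3$, inequality \eqref{eq:G} then implies Esseen's moment inequality $\mu+3B^2\le(\sqrt{10}+3)\beta$ from \cite{Esseen56}. Perturbing the lattice changes $G$ by an amount which can be much larger than $v$. The proposition identifies this first-order change as $\psi'(2\pi)/(4\pi)$, which vanishes at a resonance.
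\end{rmk}

\subsection{Expansions}\label{sec:exp}

Put $\lambda_r=\kappa_r/B^2$. Under Assumption A these numbers are bounded by $C$. With $\He_k$ the monic Hermite polynomials, let
\begin{align*}
P_1&=\frac12-\frac{\lambda_3}6\He_2,\qquad
P_2=-\frac1{12}\He_1-\Big(\frac{\lambda_4}{24}-\frac{\lambda_3}{12}\Big)\He_3-\frac{\lambda_3^2}{72}\He_5,\\
P_3&=-\Big(\frac{\lambda_5}{120}-\frac{\lambda_4}{48}+\frac{\lambda_3}{72}\Big)\He_4-\frac{\lambda_3\lambda_4-\lambda_3^2}{144}\He_6-\frac{\lambda_3^3}{1296}\He_8,
\end{align*}
and set $\Pi(\xi)=e^{-\xi^2/2}\big(\eps P_1(\xi)+\eps^2P_2(\xi)+\eps^3P_3(\xi)\big)$.

\begin{lem}[Main term]\label{lem:I0}
Under Assumption A, for all real $x$,
\[
\Big|\sqrt{2\pi}\big(I_0(x)-\Phi(\eps x)\big)-\Pi(\eps x)\Big|\le\tfrac15\bar\beta\eps^3+C\eps^4 .
\]
\end{lem}

\begin{lem}[Correction term]\label{lem:I1}
Under Assumption A, $|I_1(x)|\le C\eps^2$ for all $x$. If moreover the sum is resonant and $D\le B^{3/2}$, then
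\[
I_1(x)\le-c\,\eps^2\min(v,1)+C\eps^4(1+x^2+v+D).
\]
\end{lem}

The polynomial $P_2$ is odd, while $P_1$ and $P_3$ are even. Taylor's formula therefore gives, for $|\eps x|\le1$,
\begin{equation}\label{eq:origin}
\Pi(\eps x)=\frac\eps2+\frac{\lambda_3\eps}6+\eps^3Q_\lambda(x)+O\big(\eps^5(1+x^4)\big),
\end{equation}
where $Q_\lambda(x)=-\frac{1+\lambda_3}4x^2+P_2'(0)x+P_3(0)$ and
\begin{align*}
P_2'(0)&=-\frac1{12}-\frac{\lambda_3}4+\frac{\lambda_4}8-\frac{5\lambda_3^2}{24},\\
P_3(0)&=-\frac{\lambda_3}{24}+\frac{\lambda_4}{16}-\frac{\lambda_5}{40}+\frac{5(\lambda_3\lambda_4-\lambda_3^2)}{48}-\frac{35\lambda_3^3}{432}.
\end{align*}

\begin{exm}[Bernoulli cumulants]\label{ex:bern}
Substituting $\lambda_r=\lambda_r^*(a)$ gives
\[
Q_{\lambda^*(a)}(x)=-\frac{1+a}4\Big(x+\frac12\Big)^2+\frac{5-a^2}{48}\Big(x+\frac12\Big)-\frac1{48}+\frac{3a}{160}+\frac{a^3}{4320}.
\]
The maximum is attained at $x_a=\frac{5-a^2}{24(1+a)}-\frac12$, and equals
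\begin{equation}\label{eq:omega}
\omega(a)=\frac{(5-a^2)^2}{2304(1+a)}-\frac1{48}+\frac{3a}{160}+\frac{a^3}{4320}.
\end{equation}
As a check, the value at $x=0$ is $-1/32$ when $a=0$ and $-23/270$ when $a=1$. These agree with Stirling's formula for the central binomial coefficient and with Ramanujan's expansion for the Poisson law.
\end{exm}

\section{Bounds on the Kolmogorov distance}\label{sec:bounds}

We now combine these estimates. No normalization is assumed in this section.

\begin{thm}\label{thm:main}
Let $a_0\in(0,1)$. There is a constant $C$, depending only on $a_0$, such that for all independent centred summands with finite third moments and all $|a|\le a_0$,
\begin{equation}\label{eq:main}
\sqrt{2\pi}\,\sup_x\big(\Prob(S\le x)-\Phi(x/B)\big)\le\frac H2+\frac M6+\omega(a)H^3+CL^4,
\qquad H=\frac{2(L-aM)}{1-a^2}.
\end{equation}
\end{thm}

The opposite deviation is bounded by applying the theorem to $-S$. Minimizing $H$ over $a$ gives a bound for each value of the skewness.

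\begin{cor}[Prescribed skewness]\label{cor:skew}
Let $\theta<1$ and suppose that $|M|\le\theta L$. Define $a\in[0,1)$ by $2a/(1+a^2)=|M|/L$, and let $H=L+\sqrt{L^2-M^2}=2L/(1+a^2)$. Then
\[
\sqrt{2\pi}\,\Delta\le\frac H2+\frac{|M|}6+\omega(a)H^3+C(\theta)L^4 .
\]
In particular, if $M=0$ then $\sqrt{2\pi}\,\Delta\le L-\frac{23}{288}L^3+CL^4$.
\end{cor}

Let $a_E=\sqrt{10}-3$. Formula \eqref{eq:omega} gives $\omega(a_E)=-0.00855\ldots$, and we set
\[
\gamma=\frac{-8\,\omega(a_E)}{\sqrt{2\pi}\,(1+a_E^2)^3}=0.0252\ldots,\qquad
\gamma'=\frac{-8\,\omega(a_E)}{\sqrt{2\pi}\,(1-a_E^4)}=0.0273\ldots
\]

\begin{cor}[Esseen's constant]\label{cor:esseen}
There is an absolute constant $C$ such that, for all independent centred summands with finite third moments,
\[
\Delta\le c_EL-\gamma L^3+CL^4 .
\]
In particular $\Delta\le c_EL$ whenever $L\le\gamma/C$.
\end{cor}

The next two corollaries also cover sums for which $L$ is large because of heavy tails. For these we use a published inequality of Shevtsova \cite{Shev13}, valid for all independent centred summands:
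\begin{equation}\label{eq:shev}
\Delta\le0.3057\,(L+\tau),\qquad\tau=B^{-3}\sum_j\sigma_j^3 .
\end{equation}
Any constant below $1/\sqrt{2\pi}$ in \eqref{eq:shev} would serve our purpose.

\begin{cor}[No large summand]\label{cor:feller}
There is an absolute constant $\eta>0$ such that $\Delta\le c_EL$ whenever $\max_j\sigma_j\le\eta B$. If in addition $M=0$, then $\Delta\le L/\sqrt{2\pi}$.
\end{cor}

\begin{cor}[Identically distributed summands]\label{cor:iid}
Let $C_n$ be the supremum of $\Delta/L$ over all sums of $n$ i.i.d.\ centred variables with finite third moment. Then
\[
C_n=c_E-\frac{\gamma'}n+O(n^{-3/2}).
\]
\end{cor}

This last result sharpens the bound $C_n\le c_E$ for large $n$ from \cite{HC}, and its proof does not use \cite{HC} or \cite{Schulz}.

\begin{exm}[Binomial laws and optimality]\label{ex:binom}
Fix $a\in(-1,1)$. Choose $p_n=(1-a)/2+O(1/n)$ such that $np_n+x_a$ is an integer, and put $a_n=1-2p_n$. Let $S$ be the sum of $n$ centred Bernoulli variables of parameter $p_n$. Then $\psi(t)=2B^2(1-\cos t)$ and $\beta\le B^2$, so Assumption A holds for large $n$. Also $\bar\beta=0$, $\lambda_r=\lambda_r^*(a_n)$, $M=a_n\eps$ and $L=\frac12(1+a_n^2)\eps$. Example \ref{ex:lattice}, Lemma \ref{lem:I0} and \eqref{eq:origin} give
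\[
\sqrt{2\pi}\big(\Prob(S\le x_a)-\Phi(x_a/B)\big)=\frac\eps2+\frac M6+\omega(a)\eps^3+O(\eps^4).
\]
In \eqref{eq:main} we have $H=\eps\big(1+(a_n-a)^2/(1-a^2)\big)=\eps+O(\eps^5)$. So Theorem \ref{thm:main} is an equality up to $O(L^4)$, for every $a$. The same is true of Corollary \ref{cor:skew} when $a\ge0$.

For $a=a_E$ we have $1-a_E^2=6a_E$, hence $H/2+M/6=\sqrt{2\pi}\,c_EL$. Therefore
\[
\Delta=c_EL-\gamma L^3+O(L^4)
\]
along this sequence, and neither coefficient in Corollary \ref{cor:esseen} can be improved.
\end{exm}

\begin{exm}[Weighted random signs]
Let $X_j=\pm w_j$ with equal probabilities, where $\sum_jw_j^2=1$. Corollary \ref{cor:feller} gives
\[
\Delta\le\frac1{\sqrt{2\pi}}\sum_j|w_j|^3\qquad\mbox{whenever }\max_j|w_j|\le\eta .
\]
No arithmetic condition on the weights is needed. Equal weights show that the constant is optimal.
\end{exm}

\begin{rmk}
The function $\omega$ is convex on $[0,1]$, with $\omega(0)<0$, $\omega(7/8)<0$ and $\omega(9/10)>0$. By Corollary \ref{cor:skew}, the inequality
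\[
\Delta\le\frac{3L+3\sqrt{L^2-M^2}+|M|}{6\sqrt{2\pi}}
\]
therefore holds without remainder when $|M|\le0.99L$ and $L$ is small. The restriction on $M$ cannot be dropped: Example \ref{ex:binom} with $a=9/10$ violates the inequality for arbitrarily small $L$.
\end{rmk}

\appendix
\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:valley}]
We have
\begin{equation}\label{eq:psi2}
\psi''(t)=2B^2-\mathcal E(t),\qquad\mathcal E(t)=\sum_j\E\big[\tilde X_j^2(1-\cos t\tilde X_j)\big]\ge0 .
\end{equation}
Since $\sum_j\E|\tilde X_j|^3\le8\beta$, the bound $1-\cos y\le|y|$ gives $\mathcal E(t)\le8\beta|t|$. Thus $\psi'>0$ on $(0,B^2/(8\beta)]$, and the resonances form a closed subset of $[B^2/(8\beta),\infty)$. This proves the first two claims.

H\"older's inequality and $(1-\cos y)^3\le4(1-\cos y)$ give $\mathcal E^3\le256\beta^2\psi$. Hence $\psi''\ge B^2$ on the open set $\Omega=\{\psi<L^{-2}/256\}$.

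Let $t\in[0,T]$ satisfy $\psi(t)\le L^{-1/2}$. Then $t\in\Omega$, because $L\le1/50$. By uniform convexity, the component of $\Omega$ containing $t$ is a bounded interval. On it $\psi$ has a unique minimum, at an interior point $t^*$, and $\psi(t)\ge\frac12B^2(t-t^*)^2$. If the component contains $0$ then $t^*=0$. Otherwise $t^*$ is a resonance, so $t^*\ge T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mom}]
We treat one summand $X=X_j$ and drop the index $j$ from $f_j$, $\psi_j$, $\sigma_j$, $\bar\beta_j$ and $m_{j,r}$. Until the last paragraph, $v$ stands for $\psi_j(2\pi)$.

\emph{Step 1: rounding to a lattice.} Write $f(2\pi)=be^{-2\pi ip}$ with $b\ge0$ and $p\in[0,1)$. Put $q=1-p$ and $u=q-p$. Decompose $X=Y+J$ with $Y\in\mathbb Z-p$ and $|J|\le\frac12$. Then $\E e^{2\pi iJ}=b$ and $1-b\le v$. Since $1-\cos2\pi J\ge8J^2$ and $\sin2\pi J=2\pi J+O(J^2)$, we get
\begin{equation}\label{eq:J}
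\E J^2\le v/8,\qquad|\E Y|=|\E J|\le Cv .
\end{equation}
Let $F$ be the event that $Y\notin\{-p,q\}$. On $F$ we have $|Y|\ge1$ and $|X|\le\frac32|Y|$. Off $F$ we have $|X|\le\frac32$. Define
\[
\zeta=\E[|Y|^3\I_F],\qquad D_j=pq(u-a)^2+4\zeta .
\]
Then $D_j\ge\E[|X|^3\I[|X|>2]]$. For $\delta\in(0,1)$, the inequality $Y^2|J|\le\delta|Y|^3+\delta^{-2}|J|^3$ gives
\begin{equation}\label{eq:young}
\E[Y^2|J|\I_F]\le\delta\zeta+\delta^{-2}v .
\end{equation}

For a function $\phi$, let $\ell_\phi$ be the affine function which agrees with $\phi$ at $-p$ and $q$. Thus $\ell_\phi(0)=q\phi(-p)+p\phi(q)$. If $|\phi|\le C$ on $[-1,1]$, then by \eqref{eq:J}
\begin{equation}\label{eq:affine}
\E[\phi(Y)\I_{F^c}]=\E\ell_\phi(Y)-\E[\ell_\phi(Y)\I_F]=\ell_\phi(0)+O(v+\zeta).
\end{equation}

\emph{Step 2: the lattice inequality.} Let
\[
g(y)=\frac{2(|y|^3-ay^3)}{1-a^2}-y^2 ,
\]
so that the contribution of $X$ to $G$ is $\E g(X)-\bar\beta$. Using $p^2+q^2=(1+u^2)/2$, we find $\ell_g(0)=pq(u-a)^2/(1-a^2)$.

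Let $y=w-p$ with $w\ge2$ an integer. Computing the second divided difference of $g$ at $-p,q,y$ gives
\[
(g-\ell_g)(y)=\frac{w(w-1)}{1-a^2}\Big[(1-a)(2w+1-6p-a)+\frac{4p^3}w\Big].
\]
If $w\ge3$ or $p\le2/3$, the bracket is at least $(1-a)^2$. If $w=2$ and $2/3<p\le1$, it equals
\[
(1-a)^2-2(1-a)(3p-2)+2p^3\ge2p^3-(3p-2)^2\ge\tfrac43p^2-p^2\ge\tfrac4{27}.
\]
The substitution $(y,a,p)\mapsto(-y,-a,q)$ handles the lattice points to the left of $-p$. So $(g-\ell_g)(Y)\ge c$ on $F$.

Next, $(g-\ell_g)(y)\ge2|y|^3/(1+a_0)-C(1+y^2)$ for all $y$, and $2/(1+a_0)>1$. We can therefore choose $R\ge2$, depending only on $a_0$, such that $(g-\ell_g)(y)\ge(1+c)(|y|+\frac12)^3$ for $|y|\ge R-\frac12$. Together these bounds give
\[
(g-\ell_g)(Y)\ge|X|^3\I[|X|>R]+c|Y|^3\qquad\mbox{on }F .
\]
As $g-\ell_g$ vanishes at $Y$ off $F$, and $\E\ell_g(Y)=\ell_g(0)+O(v)$, we obtain
\begin{equation}\label{eq:lat}
\E g(Y)\ge\bar\beta+cD_j-Cv .
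\end{equation}

\emph{Step 3: the perturbation.} We have $\psi'(2\pi)=-2\Re[\overline{f(2\pi)}f'(2\pi)]=2b\,\E[X\sin2\pi J]$. By \eqref{eq:J},
\[
\frac{\psi'(2\pi)}{4\pi}=\E[YJ\I_{F^c}]+O\big(v+\E[Y^2|J|\I_F]\big).
\]
Also $g(X)=g(Y)+g'(Y)J+O(J^2)$ off $F$, while $g(X)=g(Y)+O(Y^2|J|)$ on $F$. With $h(y)=g'(y)-y$, it follows that
\begin{equation}\label{eq:pert}
\E g(X)-\frac{\psi'(2\pi)}{4\pi}=\E g(Y)+\E[\ell_h(Y)J\I_{F^c}]+O\big(v+\E[Y^2|J|\I_F]\big).
\end{equation}
The slope of $\ell_h$ is
\[
h(q)-h(-p)=\frac{6(p^2+q^2)-6au}{1-a^2}-3=\frac{3(u-a)^2}{1-a^2},
\]
and $|\ell_h(0)|\le C$. By \eqref{eq:J} and \eqref{eq:affine},
\begin{align*}
|\E[J\I_{F^c}]|&\le Cv+\E[Y^2|J|\I_F],\\
|\E[YJ\I_{F^c}]|&\le\delta\,\E[Y^2\I_{F^c}]+\delta^{-1}v\le\delta\,pq+C\delta\zeta+C\delta^{-1}v .
\end{align*}
In view of \eqref{eq:young}, the last two terms of \eqref{eq:pert} are at most $C\delta D_j+C\delta^{-2}v$ in absolute value. Taking $\delta$ small and using \eqref{eq:lat}, we arrive at
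\begin{equation}\label{eq:one}
\E g(X)-\bar\beta\ge\frac{\psi'(2\pi)}{4\pi}+cD_j-Cv .
\end{equation}

\emph{Step 4: cumulants.} Put $m_2=\sigma^2$ and $e=\sigma\sqrt v+v+\zeta$. For $2\le r\le5$, the event $F$ contributes $O(\zeta)$ to $m_r$. Off $F$ we have $|X^r-Y^r|\le C|J|(|X|+|J|)$. Hence, by \eqref{eq:affine}, $m_r$ differs by $O(e)$ from the $r$th moment of the centred Bernoulli law of parameter $p$. In particular $pq=\sigma^2+O(e)\le C(\sigma^2+v+D_j)$.

If $j\in\mathcal J$, all these moments are bounded. The contribution of $X$ to $\kappa_r$ is then
\[
pq\,\lambda_r^*(u)+O(e)=\sigma^2\lambda_r^*(a)+O\big(e+pq|u-a|\big).
\]
Since $pq|u-a|\le\sqrt{pqD_j}$, the error is $O(\sigma\sqrt{D_j+v}+D_j+v)$. If $j\notin\mathcal J$, then $\sigma^2+|m_3|\le2\beta_j\le4\bar\beta_j\le4D_j$, so the same error bound holds.

Finally let $D=\sum_jD_j$. Summing \eqref{eq:one} over $j$ gives \eqref{eq:G}. Summing the bounds of Step 4 and applying Cauchy--Schwarz gives \eqref{eq:cum}.
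\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:I0}]
Let $t_0=B^{-9/10}$. We first show that, for $0\le t\le t_0$,
\begin{equation}\label{eq:log}
\begin{gathered}
f(t)=\exp\Big(-\frac{B^2t^2}2+\sum_{r=3}^5\frac{\kappa_r(it)^r}{r!}+\rho(t)\Big),\\
|\rho(t)|\le\Big(\frac16+CB^{-1/5}\Big)\bar\beta t^3+CB^2t^6 .
\end{gathered}
\end{equation}
Put $z_j=f_j(t)-1$. Expand $e^{itX_j}$ to order five when $|X_j|\le R$ and to order two otherwise. This gives
\[
\Big|z_j+\frac{\sigma_j^2t^2}2-\sum_{r=3}^5\frac{m_{j,r}(it)^r}{r!}\Big|\le\frac{\bar\beta_jt^3}6+C\beta_jt^6 .
\]
Moreover $|z_j|\le\sigma_j^2t^2/2$ and $\sigma_jt\le\beta^{1/3}t\le CB^{-1/5}$.

For $j\in\mathcal J$ we have $|z_j|^3\le C\beta_jt^6$ and
\[
z_j^2=\tfrac14\sigma_j^4t^4+\tfrac16\sigma_j^2m_{j,3}(it)^5+O(\bar\beta_jt^5+\beta_jt^6).
\]
So $\log(1+z_j)=z_j-z_j^2/2+O(|z_j|^3)$ produces the terms of index $j$ in $\kappa_3,\kappa_4,\kappa_5$, with an admissible error. For $j\notin\mathcal J$ we keep only the terms of order two and three. The additional error is $O(\beta_jt^4+\sigma_j^4t^4)=O(B^{-1/5}\bar\beta_jt^3)$, because $\sigma_j^3\le\beta_j\le2\bar\beta_j$. Summing over $j$ proves \eqref{eq:log}.

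Now write
\[
I_0(x)=\frac12-\frac1\pi\int_0^\pi\Im\Big[e^{-itx}f(t)\frac{it}{e^{it}-1}\Big]\frac{dt}t .
\]
By \eqref{eq:decay}, the range $t>t_0$ contributes $O(\eps^4)$. On $[0,t_0]$, the terms after the first in the exponent of \eqref{eq:log} tend to $0$ uniformly as $B\to\infty$. Deleting $\rho$ therefore changes $I_0(x)$ by at most
\[
\frac{1+o(1)}\pi\int_0^\infty\Big(\frac{\bar\beta t^2}6+CB^2t^5\Big)e^{-B^2t^2/2}\,dt
\le\frac{\bar\beta\eps^3}{5\sqrt{2\pi}}+C\eps^4 .
\]

Substitute $s=Bt$, $w=is$ and $\xi=\eps x$. Since $it/(e^{it}-1)=\exp(-it/2+t^2/24+O(t^4))$, the remaining expression in square brackets is
\[
e^{-is\xi-s^2/2}\exp\big(\eps U_1+\eps^2U_2+\eps^3U_3+O(\eps^4s^4)\big),
\]
where
\[
U_1=-\frac w2+\frac{\lambda_3w^3}6,\qquad U_2=\frac{\lambda_4w^4-w^2}{24},\qquad U_3=\frac{\lambda_5w^5}{120}.
\]
For $0\le s\le B^{1/10}$, the second exponential equals
\[
1+\eps U_1+\eps^2\big(U_2+\tfrac12U_1^2\big)+\eps^3\big(U_3+U_1U_2+\tfrac16U_1^3\big)+O\big(\eps^4s(1+s)^{11}\big).
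\]
The remainder contributes $O(\eps^4)$, uniformly in $x$, and so does extending the integral of the other terms to $(0,\infty)$. The term $1$ together with the constant $\frac12$ gives $\Phi(\xi)$, by Fourier inversion. Differentiating that identity $k\ge1$ times shows that $w^k$ gives $-\He_{k-1}(\xi)\Phi'(\xi)$. Finally
\begin{align*}
U_2+\tfrac12U_1^2&=\frac{w^2}{12}+\Big(\frac{\lambda_4}{24}-\frac{\lambda_3}{12}\Big)w^4+\frac{\lambda_3^2}{72}w^6,\\
U_3+U_1U_2+\tfrac16U_1^3&=\Big(\frac{\lambda_5}{120}-\frac{\lambda_4}{48}+\frac{\lambda_3}{72}\Big)w^5+\frac{\lambda_3\lambda_4-\lambda_3^2}{144}w^7+\frac{\lambda_3^3}{1296}w^9,
\end{align*}
which yields the polynomials $P_1,P_2,P_3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:I1}]
On $(0,\pi]$ we have $t/(4\pi)\le|\K_1(t)|\le Ct$ and $\arg\K_1(t)=O(t)$. The first claim follows from \eqref{eq:decay}. So does the fact that the range $t>t_0$ contributes $O(\eps^4)$.

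Now suppose that the sum is resonant, that $D\le B^{3/2}$, and that $0<t\le t_0$. Splitting $\mathcal E$ in \eqref{eq:psi2} according to whether $|\tilde X_j|\le4$ gives, for every $y$,
\[
\mathcal E(y)\le16\psi(y)+16\sum_j\E\big[X_j^2\I[|X_j|>2]\big]\le16\psi(y)+8D .
\]
Since $\psi'(2\pi)=0$ and $\psi''\le2B^2$, we have $\psi\le v+B^2t^2$ on $[2\pi-t,2\pi]$. Taylor's formula then gives
\[
\psi(2\pi-t)\ge v+B^2t^2-Ct^2(v+D+B^2t^2).
\]
The last term is bounded on $(0,t_0]$, so
\[
|f(2\pi-t)|\le e^{-B^2t^2/2}\big(e^{-v/2}+Ct^2(v+D+B^2t^2)\big).
\]

On the other hand, by \eqref{eq:log} and $\bar\beta\le D$,
\[
\K_1(t)e^{-itx}f(t)=|\K_1(t)|\,e^{-B^2t^2/2}e^{\alpha+i\vartheta},
\]
where $\alpha$ and $\vartheta$ are real, $|\alpha|\le C(B^2t^4+Dt^2)\le1$ and $|\vartheta|\le t|x|+C(t+B^2t^3)$. We have $e^\alpha\cos\vartheta\ge1-C(|\alpha|+\vartheta^2)$. The integrand of $I_1$ is therefore at most
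\[
|\K_1(t)|\,e^{-B^2t^2/2}\Big[-(1-e^{-v/2})+C\big(t^2(1+x^2+v+D)+B^2t^4+B^4t^6\big)\Big].
\]
Integrating over $(0,t_0]$ gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $2L/(1+a_0)\le H\le2L/(1-a_0)$. If $L$ is not small, the claim holds after enlarging $C$. We may thus work under Assumption A. Fix $x$, and put
\[
\xi=\eps x,\qquad N=\sqrt{2\pi}\big(\Prob(S\le x)-\Phi(\xi)\big),\qquad N_0=\frac H2+\frac M6 .
\]
If $N<N_0-\eps^2$ there is nothing to prove, because $|\omega(a)|H^3\le C\eps^3$. So suppose that $N\ge N_0-\eps^2$.

By \eqref{eq:smooth} and Lemma \ref{lem:I0},
\begin{equation}\label{eq:start}
N\le\Pi(\xi)+\tfrac15\bar\beta\eps^3+\sqrt{2\pi}\,I_1(x)+C\eps^4 .
\end{equation}
Let
\[
H'=H-\bar\beta\eps^3=\eps+G\eps^3,\qquad M'=\kappa_3\eps^3=\lambda_3\eps .
\]
From $|\mu-\kappa_3|\le\bar\beta$ and $|\kappa_3|\le\beta-\bar\beta$ we get
\begin{equation}\label{eq:prime}
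\frac{H'}2+\frac{M'}6+\frac{\bar\beta\eps^3}3\le N_0,\qquad
H'-|M'|\ge H-L\ge c\eps .
\end{equation}
We also have a lower bound on $G$. If the sum is resonant, Proposition \ref{prop:mom} gives
\begin{equation}\label{eq:Glow}
G\ge cD-Cv\ge-C\sqrt B .
\end{equation}
If it is not, then $\beta=AB^2/(2\pi)$, and so $G\ge\frac{1-a_0}{1+a_0}\beta-B^2=B^2$.

\emph{Step 1: first order.} Put $E=e^{-\xi^2/2}$. Since $0\le\xi^2E\le2(1-E)$,
\[
E\Big(\frac{H'}2+\frac{M'}6(1-\xi^2)\Big)\le\frac{H'}2+\frac{M'}6-\frac{H'-|M'|}2(1-E).
\]
The left side equals $\eps EP_1(\xi)+\frac12G\eps^3E$. The other two terms of $\Pi(\xi)$ are $O(\eps^2)$, and so is $I_1(x)$. Hence \eqref{eq:start} and \eqref{eq:prime} give
\[
N\le N_0-c\eps(1-E)-\tfrac12G\eps^3E+C\eps^2 .
\]
As $N\ge N_0-\eps^2$ and $G\ge-C\sqrt B$, we deduce first that $1-E\le C\eps$, and then that $G\le CB$. Thus the sum is resonant. By \eqref{eq:Glow} and \eqref{eq:cum},
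\begin{equation}\label{eq:apriori}
x^2\le CB,\qquad\bar\beta\le D\le CB,\qquad H=\eps+O(\eps^2),\qquad|\lambda_r-\lambda_r^*(a)|\le C\eps\sqrt{D+v}.
\end{equation}

\emph{Step 2: third order.} By \eqref{eq:apriori}, the remainder in \eqref{eq:origin} is $O(\eps^4(1+x^2))$, and the second part of Lemma \ref{lem:I1} applies. By \eqref{eq:prime},
\[
\frac\eps2+\frac{\lambda_3\eps}6+\frac{\bar\beta\eps^3}5\le N_0-\frac{G\eps^3}2 .
\]
Inserting all this in \eqref{eq:start} gives
\[
N\le N_0-\tfrac12G\eps^3+\eps^3\big(Q_\lambda(x)+C\eps x^2\big)-c\,\eps^2\min(v,1)+C\eps^4(1+v+D).
\]
By \eqref{eq:apriori}, the coefficients of the quadratic $Q_\lambda(x)+C\eps x^2$ differ from those of $Q_{\lambda^*(a)}$ by $O(\eps(1+\sqrt{D+v}))$, which is $O(\sqrt\eps)$. The leading coefficient of $Q_{\lambda^*(a)}$ is at most $-(1-a_0)/4$. Example \ref{ex:bern} therefore gives
\[
Q_\lambda(x)+C\eps x^2\le\omega(a)+C\eps(1+D+v).
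\]
Using \eqref{eq:Glow}, we obtain
\[
N\le N_0+\omega(a)\eps^3+C\eps^4-(c\eps^3-C\eps^4)D-\big(c\,\eps^2\min(v,1)-C\eps^3v\big).
\]
Both expressions in parentheses are nonnegative for small $\eps$. For the second, this is because $v\le C\sqrt B$ implies $\eps^3v\le C\eps^{5/2}\min(v,1)$. Since $\eps^3=H^3+O(\eps^4)$ and $\eps\le CL$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:skew}]
We may assume that $M\ge0$ and that $L$ is small. Note that
\[
\Phi(x/B)-\Prob(S\le x)\le\Prob(-S\le-x)-\Phi(-x/B).
\]
Apply Theorem \ref{thm:main} to $S$ with parameter $a$, and to $-S$ with parameter $-a$. In both cases $H=2L/(1+a^2)$. The second bound is at most the first, because $M\ge aL$ and $|\omega(a)-\omega(-a)|\le Ca$. For $M=0$, use $\omega(0)=-23/2304$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:esseen}]
We may assume that $L$ is small. If $|M|>\frac45L$, apply Theorem \ref{thm:main} to $S$ and to $-S$, each time with $a=\pm\frac12$ of the same sign as the skewness. This gives
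\begin{equation}\label{eq:far}
\sqrt{2\pi}\,\Delta\le\tfrac43L-\tfrac12|M|+CL^3\le\tfrac{14}{15}L+CL^3,
\end{equation}
which is enough because $\sqrt{2\pi}\,c_E>1$.

If $|M|\le\frac45L$, Corollary \ref{cor:skew} applies with $a\in[0,\frac12]$. Since $1-6a_E=a_E^2$ and $\sqrt{2\pi}\,c_E=1/(6a_E)$, it reads
\begin{equation}\label{eq:near}
\sqrt{2\pi}\,\frac\Delta L\le\sqrt{2\pi}\,c_E-\frac{(a-a_E)^2}{6a_E(1+a^2)}+\frac{8\omega(a)}{(1+a^2)^3}L^2+CL^3 .
\end{equation}
Replacing $a$ by $a_E$ in the coefficient of $L^2$ costs at most $C|a-a_E|L^2$. The preceding term absorbs this up to $CL^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:feller}]
By Corollaries \ref{cor:skew} and \ref{cor:esseen}, there is an absolute constant $L_0>0$ such that both claims hold when $L\le L_0$. Take $\eta=L_0/6$. If $L>L_0$, then $\tau\le\max_j\sigma_j/B\le L/6$, and \eqref{eq:shev} gives $\Delta\le0.36L<L/\sqrt{2\pi}$.
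\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iid}]
The lower bound follows from Example \ref{ex:binom} with $a=a_E$, where $nL^2=(1+a_n^2)^2/(1-a_n^2)$.

For the upper bound, let the summands be copies of $X$, with $\E X^2=1$ and $\E X^3\ge0$. Put $b=\E|X|^3$, so that $L=b/\sqrt n$ and $\tau=1/\sqrt n$. If $b\ge6$, then $\Delta\le0.36L$ by \eqref{eq:shev}. So assume that $b<6$. By \eqref{eq:far} we may also assume that $M\le\frac45L$, and then \eqref{eq:near} holds with $a\in[0,\frac12]$.

We need the fact that two-point laws minimize $b$ for given $a$. Let $m=\E X_+=\E X_-$ and $s^2=b/(2(1+a^2))$. Then $\E X_\pm^3=s^2(1\pm a)^2$. By Cauchy--Schwarz and H\"older,
\[
1=\E X_+^2+\E X_-^2\le2s\sqrt m,\qquad
1\ge\Prob(X>0)+\Prob(X<0)\ge\frac{2m^{3/2}}{s(1-a^2)} .
\]
Eliminating $m$ gives $b^2\ge(1+a^2)^2/(1-a^2)$.

On $[0,\frac12]$ we have $\omega(a)\le\frac{25}{2304}-\frac1{48}+\frac3{320}+\frac1{34560}<0$. The term containing $L^2$ in \eqref{eq:near} is therefore at most $8\omega(a)/((1-a^4)n)$. As in the proof of Corollary \ref{cor:esseen}, we may replace $a$ by $a_E$ in this term at a cost $O(n^{-2})$. This gives $\Delta/L\le c_E-\gamma'/n+O(n^{-3/2})$.
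\end{proof}

\end{document}
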